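# Almost complete graphs with small Colin de Verdière parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $n$-vertex graphs $G$ of minimum degree $(1-o(1))n$ with
$$\mu(G)+\mu(\overline G)=O\big(n\sqrt{\log\log n/\log n}\big).$$
This disproves McCarty's extremal conjecture and the graph complement conjecture of Kotlov, Lovász and Vempala, even up to constant factors. It also shows that the supremum of the average degrees of graphs with $\mu\le t$ is $t(\log t)^{1/2+o(1)}$.

The main tool is a new nullity inequality for matrices with nonpositive off-diagonal entries. The same inequality improves the bound of Jiang, Tidor, Yao, Zhang and Zhao on the second eigenvalue multiplicity of connected bounded-degree graphs from $O(n/\log\log n)$ to $O(n/\log n)$.

## 1. Introduction

Graphs are finite and simple, logarithms are natural, and eigenvalues are counted with multiplicity. We write $e(G)$ for the number of edges of $G$. The Colin de Verdière parameter $\mu(G)$ is the largest nullity of a real symmetric matrix $M$, indexed by $V(G)$, such that:

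* **(M1)** for $u\ne v$, we have $M_{uv}<0$ if $uv$ is an edge and $M_{uv}=0$ otherwise;
* **(M2)** $M$ has exactly one negative eigenvalue;
* **(M3)** the only symmetric matrix $X$ with $MX=0$ that vanishes on the diagonal and on the edges is $X=0$.

The parameter is minor-monotone, and $\mu(K_h)=h-1$. For a graph with an edge, $\mu$ is the maximum of its values on the components [2, 4].

### The conjectures and previous results

**Conjecture A** (McCarty [8]; also asked by Nevo [11] and Tait [13]). If $G$ has $n\ge t$ vertices and $\mu(G)\le t$, then $e(G)\le tn-\binom{t+1}2$.

**Conjecture B** (Kotlov, Lovász and Vempala [7]). Every $n$-vertex graph satisfies $\mu(G)+\mu(\overline G)\ge n-2$.

McCarty proved Conjecture A when $\mu(G)\le7$, when $\mu(G)\ge n-6$, and when $G$ or $\overline G$ is chordal. Conjecture B holds for planar graphs [7] and chordal graphs [10]. McCarty also pointed to the weak forms $e(G)=O(\mu(G)n)$ and $\mu(G)+\mu(\overline G)=\Omega(n)$.

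Put
$$f(t)=\sup\{e(G)/|V(G)|:\mu(G)\le t\}.$$
The best general bounds I know are
$$t\le f(t)=O\big(t\sqrt{\log t}\big),\qquad \mu(G)+\mu(\overline G)=\Omega\big(n/\sqrt{\log n}\big).$$
The first inequality comes from the examples in [8]. The other two follow from the Kostochka–Thomason theorem [6, 14] that an $n$-vertex graph with no $K_h$ minor has $O(nh\sqrt{\log h})$ edges.

The question behind [8] is whether the factor $\sqrt{\log t}$, which is necessary for clique minors, disappears for $\mu$. We show that almost all of it remains.

### New results

**Theorem 1.** Let $n$ be sufficiently large and let $1/n\le q\le 1/\log n$.

1. There is an $n$-vertex graph $G$ with minimum degree at least $(1-q)(n-1)$ and
$$\mu(G)\le 400\,n\sqrt{\frac{\log(1/q)}{\log n}}.$$
2. Every $n$-vertex graph $G$ with at least $(1-q)\binom n2$ edges has
$$\mu(G)\ge \frac n{20}\sqrt{\frac{\log(1/q)}{\log n}}.$$

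Part 1 is the main result. For these graphs, Conjecture A predicts $\mu(G)\ge(1-\sqrt q)n-1$. Part 2 is a standard clique-minor argument, included to show that part 1 has the optimal order throughout the range.

**Corollary 2.** There are absolute constants $c,C>0$ such that, for all sufficiently large $t$ and $n$,
$$c\,t\sqrt{\frac{\log t}{\log\log t}}\le f(t)\le C\,t\sqrt{\log t}$$
and
$$\frac{c\,n}{\sqrt{\log n}}\le\min_{|V(G)|=n}\big(\mu(G)+\mu(\overline G)\big)\le C\,n\sqrt{\frac{\log\log n}{\log n}}.$$

Thus Conjecture A fails for every large $t$, Conjecture B fails for every large $n$, and both weak forms are false. Nevo's conjecture that graphs with $\mu\le t$ are generically $t$-stress-free [11, Conjecture 1.5] implies Conjecture A, so it is false too.

The method has a second application. In their solution of the fixed-angle equiangular lines problem, Jiang, Tidor, Yao, Zhang and Zhao [5] proved that the $j$-th adjacency eigenvalue of a connected graph of maximum degree $\Delta$ has multiplicity $O_{\Delta,j}(n/\log\log n)$. For the second eigenvalue of the normalized adjacency matrix, McKenzie, Rasmussen and Srivastava [9] obtained $O_\Delta(n/(\log n)^{1/5-o(1)})$. Balla and Bucić [1] gave improvements in certain parameter ranges, and [3] gives examples with multiplicity of order $\sqrt{n/\log n}$.

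**Theorem 3.** Let $G$ be a connected $n$-vertex graph of maximum degree at most $\Delta$, where $\Delta\ge2$. Let $M$ be any real symmetric matrix satisfying (M1). For $1\le j<n$, the $j$-th smallest eigenvalue of $M$ has multiplicity at most
$$300\,\frac{n\log\Delta}{\log(n/j)}.$$
In particular, the second largest adjacency eigenvalue has multiplicity $O(n\log\Delta/\log n)$.

To my knowledge, Theorem 1(1), the counterexamples in Corollary 2, and Theorem 3 are new. The account of the literature is from memory.

### Notation

We write $M[S]$ for a principal submatrix. Two vertex sets are *anticomplete* if they are disjoint and no edge joins them.

For matrices, $\le$ is the entrywise order and $\preceq$ is the positive semidefinite order. The operator norm $\|\cdot\|$ and the Frobenius norm $\|\cdot\|_F$ are both monotone on entrywise nonnegative matrices.

Passing to a principal submatrix does not increase the number of negative eigenvalues. Also, by considering kernel vectors that vanish on $Z$, we have
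$$\dim\ker M\le |Z|+\dim\ker M[V\setminus Z].\tag{1}$$

## 2. A nullity inequality

Suppose that a positive semidefinite matrix of order $n$ has nonpositive off-diagonal entries, and that its principal submatrices of order at most $r$ are positive definite. By the Perron–Frobenius theorem, its nullity is at most $n/(r+1)$. The next theorem gives a comparable bound when a few negative eigenvalues are allowed.

**Theorem 4.** Let $M$ be a real symmetric matrix indexed by an $n$-element set $V$, with nonpositive off-diagonal entries and at most $\nu$ negative eigenvalues. Let $\Gamma$ be the graph of its nonzero off-diagonal entries. Let $s\ge4$ be an integer, let $L\ge1$, and let $\mathcal S$ be a family of subsets of $V$ such that:

* **(a)** $M[S]$ is positive definite for every $S\in\mathcal S$;
* **(b)** every set of at most $3s$ vertices that is connected in $\Gamma$ lies in a member of $\mathcal S$;
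* **(c)** every vertex lies in at most $L$ members of $\mathcal S$.

Then
$$\dim\ker M\le \frac{9n}{s}+5\nu sL^2.$$

Bounding multiplicity by local walk counts is the approach of [5] and [9]. Here we truncate the classical walk expansion of an inverse matrix by the number of *distinct vertices* visited, with no restriction on length. A fixed-point rescaling then removes all dependence on the sizes of the entries.

**Proof.** By (a) and (b), the diagonal entries of $M$ are positive.

**Step 1: truncated inverses.** Let $K$ be any symmetric matrix with nonpositive off-diagonal entries and graph $\Gamma$, such that $K[S]$ is positive definite for all $S\in\mathcal S$.

The *range* of a walk $\gamma=(v_0,\dots,v_k)$ in $\Gamma$ is its number of distinct vertices. We allow $k=0$. Define
$$w^\circ(\gamma)=\prod_{i=0}^{k-1}\frac{-K_{v_iv_{i+1}}}{K_{v_iv_i}},\qquad w(\gamma)=\frac{w^\circ(\gamma)}{K_{v_kv_k}}.$$
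These weights are positive, and $w$ is invariant under reversing the walk. For a concatenation of walks, $w(\gamma\gamma')=w^\circ(\gamma)w(\gamma')$.

Let $R_j(K)$ be the symmetric matrix whose $(u,v)$ entry is the sum of $w(\gamma)$ over all walks from $u$ to $v$ of range at most $j$.

For $S\in\mathcal S$, write $K[S]=\Lambda-A$, where $\Lambda$ is the diagonal part. The nonnegative matrix $\Lambda^{-1/2}A\Lambda^{-1/2}$ has largest eigenvalue less than $1$, so its spectral radius is less than $1$. The Neumann series therefore shows that $(K[S]^{-1})_{uv}$ is the sum of $w(\gamma)$ over all walks from $u$ to $v$ inside $S$. Pad these inverses with zeros. Then (b) gives
$$0\le R_j(K)\le\sum_{S\in\mathcal S}K[S]^{-1}\qquad(1\le j\le3s).\tag{2}$$
In particular, these walk sums converge.

**Step 2: rescaling.** Put $\beta=2/s\le1/2$. For $d$ in the box $\prod_{v}[0,M_{vv}]$, define
$$\Phi(d)_v=\frac{\beta}{R_s(M+\operatorname{diag}d)_{vv}}.$$
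The denominator is finite by (2). It is continuous in $d$, since each walk weight is continuous and is dominated by its value at $d=0$. The walk of length zero contributes $1/(M_{vv}+d_v)$, so
$$0<\Phi(d)_v\le\beta(M_{vv}+d_v)\le M_{vv}.$$
By Brouwer's theorem, $\Phi$ has a fixed point $d$, and all its coordinates are positive.

Let $D=\operatorname{diag}d$. Replacing $K$ by $D^{-1/2}KD^{-1/2}$ multiplies the weight $w$ of every walk from $u$ to $v$ by $\sqrt{d_ud_v}$. Replacing $M$ by $D^{-1/2}MD^{-1/2}$ changes neither the hypotheses nor the nullity.

Make this replacement, and from now on put $K=M+I$ and $R_j=R_j(K)$. The fixed-point equation becomes
$$(R_s)_{vv}=\beta\qquad\text{for all }v.\tag{3}$$
For $S\in\mathcal S$ we have $K[S]\succeq I$. Hence (c) gives $\sum_S K[S]^{-1}\preceq LI$, and (2) yields
$$\|R_j\|\le L\qquad(1\le j\le3s).\tag{4}$$

**Step 3: walk decompositions.** For $1\le j\le2s$, let $(E_j)_{uv}$ be the sum of $w^\circ(\gamma)$ over the walks from $u$ to $v$ that have range exactly $j+1$ and visit $v$ only at the end. We claim that, for these $j$,
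$$\beta(E_1+\dots+E_j)\le R_{j+s},\tag{5}$$
$$R_jK=I-E_j,\tag{6}$$
$$R_{2s}\le R_j+E_jR_{2s}.\tag{7}$$

For (5), take a walk counted by $(E_1+\dots+E_j)_{uv}$ and append a closed walk at $v$ of range at most $s$. The result has range at most $j+s$. The two pieces can be recovered by cutting at the first visit to $v$. Now use (3). This also shows that $E_j$ is finite.

For (6), write
$$(R_jK)_{uv}=(R_j)_{uv}K_{vv}-\sum_{z\ne v}(R_j)_{uz}(-K_{zv}).$$
The first term sums $w^\circ$ over the walks from $u$ to $v$ of range at most $j$. The second sums $w^\circ$ over the walks from $u$ to $v$ of positive length whose range before the last step is at most $j$. After cancellation, the first term leaves only the walk of length zero, if $u=v$. The second leaves exactly the walks counted by $E_j$.

For (7), consider a walk of range at most $2s$. Either its range is at most $j$, or we can cut it when it first reaches its $(j+1)$-st distinct vertex. In the second case, the first piece is counted by $E_j$ and the second by $R_{2s}$.

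**Step 4: traces.** Put
$$R=R_{2s},\qquad \bar R=\frac1s\sum_{j=1}^sR_j,\qquad \bar E=\frac1s\sum_{j=1}^sE_j.$$
Then $0\le\bar R\le R_s\le R$, and (5) gives $0\le\bar E\le R/2$.

If $Mx=0$, then $Kx=x$, so (6) gives $(\bar R+\bar E)x=x$. Applying this to an orthonormal basis of $\ker M$, we obtain
$$\dim\ker M\le\|\bar R+\bar E\|_F^2\le\tfrac94\|R\|_F^2.\tag{8}$$

Average (7) over $1\le j\le s$ and take traces. By (3),
$$\operatorname{tr}R\le\operatorname{tr}\bar R+\operatorname{tr}(\bar ER)\le\frac{2n}s+\frac12\|R\|_F^2.\tag{9}$$

Next, (6) gives
$$RMR=R-E_{2s}R-R^2.\tag{10}$$
By (4) and (5), $\|E_{2s}\|\le L/\beta=sL/2$. Therefore
$$\|RMR\|\le L+\tfrac12sL^2+L^2\le sL^2.$$

The symmetric matrix $RMR$ has at most $\nu$ negative eigenvalues. Indeed, $R$ maps any subspace on which $RMR$ is negative definite injectively to a subspace on which $M$ is negative definite. Hence $\operatorname{tr}(RMR)\ge-\nu sL^2$.

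Since $E_{2s}R$ is entrywise nonnegative, (9) and (10) now give
$$-\nu sL^2\le\operatorname{tr}R-\|R\|_F^2\le\frac{2n}s-\frac12\|R\|_F^2.$$
Thus $\|R\|_F^2\le4n/s+2\nu sL^2$, and (8) completes the proof. ∎

## 3. The construction: proof of Theorem 1(1)

The complement of our graph will be a union of random complete bipartite graphs. We will show that every matrix satisfying (M1)–(M3) meets the hypotheses of Theorem 4 after a few vertices are deleted.

Positive definite submatrices come from the following variant of a standard argument; compare [4].

**Lemma 5.** Let $M$ satisfy (M1)–(M3) for $G$. If $S_1,\dots,S_4$ are nonempty and pairwise anticomplete, then some $M[S_a]$ is positive definite.

**Proof.** Otherwise, for each $a$ choose a nonzero vector $z_a$ supported on $S_a$ with $z_a^TMz_a\le0$. By (M1), $z_a^TMz_b=0$ for $a\ne b$.

Let $\pi$ be an eigenvector for the negative eigenvalue of $M$. Choose nonzero vectors $x\in\operatorname{span}(z_1,z_2)$ and $y\in\operatorname{span}(z_3,z_4)$ orthogonal to $\pi$. Then $x^TMx\le0$ and $y^TMy\le0$. Since $M$ is positive semidefinite on the invariant subspace $\pi^\perp$, we get $Mx=My=0$.

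The supports of $x$ and $y$ are anticomplete, so $X=xy^T+yx^T$ contradicts (M3). ∎

### Parameters

Put
$$\ell=\frac{\log n}{\log(1/q)},$$
so that $n=q^{-\ell}$ and $1\le\ell\le\log n$. We need a graph with $\mu(G)\le400n/\sqrt\ell$. If $\sqrt\ell<120$, the complete graph works. Otherwise, set
$$s=\lfloor\sqrt\ell/30\rfloor\ge4,\qquad r=3s,\qquad p=q^4,\qquad m=\lceil q^{-6}\rceil.$$

All estimates below hold for large $n$, uniformly in $q$. Both $2m$ and $2/p$ are at most $q^{-7}$, and $21r^2\le\ell/4$. Hence
$$(2m)^{3r^2}\le n^{1/4},\qquad (2/p)^{3r^2}\le n^{1/4}.\tag{11}$$
In particular, $2m\le n^{1/4}$ and $pn\ge n^{3/4}$. Also $pm\ge q^{-2}\ge(\log n)^2$.

### The graph

Let $V$ be a set of size $n$. The next lemma is the usual random construction of a sampler.

**Lemma 6.** There are sets $X_1,Y_1,\dots,X_m,Y_m\subseteq V$, with $X_i\cap Y_i=\emptyset$ for each $i$, such that:

1. each set has at most $2pn$ elements, and each vertex lies in at most $4pm$ of the sets;
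2. for all $U,U'\subseteq V$ of size at least $m$, there is an $i$ with
$$|U\cap X_i|\ge\tfrac p2|U|\quad\text{and}\quad|U'\cap Y_i|\ge\tfrac p2|U'|.$$

**Proof.** Independently for each pair $(v,i)$, put $v$ in $X_i$ with probability $p$, in $Y_i$ with probability $p$, and in neither otherwise. By the Chernoff bound, property 1 fails with probability at most
$$2me^{-pn/3}+ne^{-2pm/3}=o(1).$$

Fix a set $U$ of size $u\ge m$. The events $|U\cap X_i|<pu/2$ are independent over $i$, and each has probability at most $e^{-pu/8}$. So the probability that at least $m/2$ of them occur is at most $2^me^{-pum/16}$. The same holds for the sets $Y_i$.

Summing over all $U$ and both kinds of set gives at most
$$2\sum_{u\ge m}n^u2^me^{-pum/16}\le2\sum_{u\ge1}\Big(2n\,e^{-(\log n)^2/16}\Big)^u=o(1).$$
Thus, with probability $1-o(1)$, for all $U$ and $U'$ each inequality in property 2 holds for more than half of the indices. Some index then satisfies both. ∎

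Fix such sets. **Let $G$ be the complete graph on $V$ with all edges between $X_i$ and $Y_i$ deleted, for every $i$.** Each vertex has degree at most
$$4pm\cdot2pn\le16q^2n\le q(n-1)$$
in $\overline G$. So $G$ has the required minimum degree.

A *cell* is an intersection of $3r$ sets from the list $X_1,Y_1,\dots,X_m,Y_m$. A *region* is a union of $r$ cells. Repetitions are allowed in both definitions. By (11), there are at most $n^{1/4}$ regions.

**Lemma 7.** Let $\mathcal F$ be a family of at least $\sqrt n$ pairwise disjoint $r$-subsets of $V$. Then there are four pairwise anticomplete regions, each containing a member of $\mathcal F$.

**Proof.** List the elements of each $T\in\mathcal F$ as $T(1),\dots,T(r)$. Start with $\mathcal F_1=\dots=\mathcal F_4=\mathcal F$. Process, in any order, all quadruples $(a,b,g,h)$ with $1\le a<b\le4$ and $1\le g,h\le r$.

At the step for $(a,b,g,h)$, apply Lemma 6(2) to
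$$U=\{T(g):T\in\mathcal F_a\},\qquad U'=\{T(h):T\in\mathcal F_b\},$$
and let $i$ be the resulting index. Keep in $\mathcal F_a$ only the members with $T(g)\in X_i$. Keep in $\mathcal F_b$ only those with $T(h)\in Y_i$. Assign $X_i$ to the pair $(a,g)$ and $Y_i$ to the pair $(b,h)$.

The members of $\mathcal F$ are disjoint, so at the start of each step $|U|=|\mathcal F_a|$ and $|U'|=|\mathcal F_b|$. Each family is thinned $3r^2$ times, and keeps at least a fraction $p/2$ of its members each time. By (11), its size is always at least
$$\sqrt n\,(p/2)^{3r^2}\ge n^{1/4}\ge m.$$
So every application of Lemma 6 is valid, and the final families are nonempty.

Each pair $(a,g)$ is assigned $3r$ sets. Let $C_{a,g}$ be their intersection, and put $S_a=\bigcup_gC_{a,g}$. This region contains every surviving member of $\mathcal F_a$.

For $a<b$ and any $g,h$, there is an $i$ with $C_{a,g}\subseteq X_i$ and $C_{b,h}\subseteq Y_i$. These two cells are therefore anticomplete. Hence so are $S_a$ and $S_b$. ∎

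### Bounding $\mu(G)$

Let $M$ satisfy (M1)–(M3) for $G$. Call an $r$-subset of $V$ *bad* if it lies in no region $S$ for which $M[S]$ is positive definite. By Lemmas 5 and 7, every family of pairwise disjoint bad sets has fewer than $\sqrt n$ members.

Let $Z$ be the union of a maximal such family, and let $W=V\setminus Z$. Then $|Z|\le3s\sqrt n$, we have $|W|\ge r$, and $W$ contains no bad set. So every subset of $W$ of size at most $r=3s$ lies in a member of
$$\mathcal S=\{S\cap W:\ S\text{ is a region and }M[S]\text{ is positive definite}\}.$$

Theorem 4 applies to $M[W]$ with $\nu=1$ and $L=n^{1/4}$. Together with (1), it gives
$$\dim\ker M\le3s\sqrt n+\frac{9n}s+5s\sqrt n\le\frac{10n}s,$$
where the last step uses $s^2\le\log n$. Finally, $s\ge\frac45\cdot\frac{\sqrt\ell}{30}$, so $\mu(G)\le400n/\sqrt\ell$. ∎

## 4. Sharpness and the two conjectures

**Proof of Theorem 1(2).** We use random branch sets, as in the work on clique minors [6, 14]. Keep the notation $\ell=\log n/\log(1/q)$.

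Let $W$ be the set of vertices of degree at most $2qn$ in $\overline G$, and let $N=|W|$. Then $N\ge n/2$. Put $\theta=6q$. Since $qn\ge1$, each vertex of $W$ has at most $\theta N$ non-neighbours, counting itself.

Let $r=\lceil3\sqrt\ell\rceil\le4\sqrt\ell$ and $k=\lfloor N/r\rfloor$. For large $n$,
$$\theta\le\min(\sqrt q,1/8),\qquad r\theta\le1/4,\qquad r\le N/2.$$

Order $W$ uniformly at random, and let $T_1,\dots,T_k$ be the first $k$ consecutive blocks of size $r$. Let $U_i$ be the set of vertices of $W\setminus T_i$ with no neighbour in $T_i$. Call $T_i$ *good* if $G[T_i]$ is connected and $|U_i|\le4N\theta^r$.

The first vertex of $T_i$ is adjacent to all the others with probability at least $1-r\theta\ge3/4$. Also $\mathbb E|U_i|\le N\theta^r$. By Markov's inequality, $T_i$ is good with probability at least $1/2$.

Condition on a good block $T_i$. For $j\ne i$, the probability that $T_j\subseteq U_i$ is at most
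$$(8\theta^r)^r\le\theta^{r^2/2}\le q^{r^2/4}\le n^{-2}.$$
So the expected number of anticomplete pairs of good blocks is at most $1$.

Delete one block from each such pair. In some outcome, at least $k/2-1$ good blocks remain, and they are the branch sets of a clique minor. Therefore
$$\mu(G)\ge k/2-2\ge \frac{n}{20\sqrt\ell}$$
for large $n$. ∎

**Proof of Corollary 2.** The upper bound on $f(t)$ and the lower bound on $\mu(G)+\mu(\overline G)$ follow from the Kostochka–Thomason theorem. For the latter, apply it to the denser of $G$ and $\overline G$.

For the other two bounds, let $G_n$ be the graph from Theorem 1(1) with $q=1/\log n$. Then
$$\mu(G_n)\le400n\sqrt{\log\log n/\log n}.$$

*The complement bound.* Every graph $H$ satisfies
$$\binom{\mu(H)+1}2\le e(H)+|V(H)|,$$
a weak form of a theorem of Pendavingh [12]. To see this, take an optimal matrix $M$ for $H$. The symmetric matrices $X$ with $MX=0$ form a space of dimension $\binom{\mu(H)+1}2$. By (M3), each is determined by its entries on the diagonal and the edges.

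Applying this to $\overline{G_n}$ gives
$$\mu(\overline{G_n})\le\sqrt{qn^2+2n}\le\frac{2n}{\sqrt{\log n}}.$$
Adding the bound on $\mu(G_n)$ proves the claim.

*The extremal function.* Given a large $t$, take
$$n=\left\lfloor\frac t{400}\sqrt{\frac{\log t}{\log\log t}}\right\rfloor.$$
Then $n\ge t$. Since $\log\log x/\log x$ is eventually decreasing, $\mu(G_n)\le t$. As $e(G_n)\ge n^2/3$, we get $f(t)\ge n/3$. Disjoint unions of copies of $G_n$ give arbitrarily large examples for the same $t$. ∎

## 5. Eigenvalue multiplicity: proof of Theorem 3

Subtract a multiple of $I$ so that the $j$-th smallest eigenvalue of $M$ is $0$. Then $M$ has fewer than $j$ negative eigenvalues. Put
$$s=\left\lfloor\frac{\log(n/j)}{14\log\Delta}\right\rfloor.$$
If $s<4$, the claimed bound exceeds $n$. So assume $s\ge4$. Note that $3s<n$.

Choose a maximal family of pairwise anticomplete sets $T$ such that $|T|\le3s+1$ and $M[T]$ has a negative eigenvalue. The family has fewer than $j$ members, since $M$ is block diagonal on their union. Let $Z$ consist of all vertices within distance $2$ of this union. Then
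$$|Z|\le j(3s+1)(\Delta^2+1)\le js\Delta^{12s}.$$

Let $\mathcal S$ be the family of connected subsets of $V(G)\setminus Z$ of size at most $3s$. We claim that $M[S]$ is positive definite for each $S\in\mathcal S$.

Suppose not. Since $G$ is connected, we can add a neighbour to $S$ to obtain a larger connected set $S^+$. By the Perron–Frobenius theorem, the least eigenvalue of $M[S^+]$ is strictly smaller than that of $M[S]$, so it is negative. But $S^+$ is anticomplete to every member of the chosen family, contradicting maximality.

A vertex lies in at most $\Delta^{2(i-1)}$ connected sets of size $i$, as one sees by walking around a spanning tree. So Theorem 4 applies to $M[V(G)\setminus Z]$ with $L=\Delta^{6s}$. Using (1), we get
$$\dim\ker M\le\frac{9n}s+6js\Delta^{12s}\le\frac{15n}s,$$
because $s^2\le\Delta^{2s}$ and $j\Delta^{14s}\le n$. The theorem follows from
$$s\ge\frac45\cdot\frac{\log(n/j)}{14\log\Delta}.\qquad ∎$$

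## 6. What remains

Both estimates in Corollary 2 leave a gap of a factor $\sqrt{\log\log}$, which I have not closed. The counterexamples are very large, and the proof does not locate the least $t$ for which Conjecture A fails.

The results do not decide Colin de Verdière's inequality $\chi(G)\le\mu(G)+1$. They do show that minimum degree is not $O(\mu)$, so degeneracy alone cannot give any colouring bound linear in $\mu$.
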